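\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.9cm,right=2.9cm,top=2.8cm,bottom=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\DeclareMathOperator{\supp}{supp}

\title[Free vibrations on boxes]{Free vibrations for nonlinear wave equations on boxes in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $T$-periodic solutions of
\[
u_{tt}-\Delta u+f(u)=0\ \text{ in }\R\times\Omega,\qquad u=0\ \text{ on }\R\times\partial\Omega,
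\]
where $\Omega=\prod_{i=1}^n(0,L_i)$, $n\geq2$, and every $L_i^2/T^2$ is rational. The function $f$ is smooth, odd and of subcritical exponential growth. For large classes of superlinear $f$, containing all odd powers $u^3,u^5,\dots$ and $\sinh u$, we obtain infinitely many classical solutions in every dimension. For these nonlinearities this extends to membranes and higher dimensional boxes the theorem of Rabinowitz [Comm. Pure Appl. Math. 31 (1978) 31--68] on the vibrating string. When $f'(0)\geq0$ and $f(t)/t$ is strictly increasing for $t>0$, we give a necessary and sufficient condition for existence. The solutions have many peaks in frequency space, placed at generic integer points of a hyperboloid.
\end{abstract}
\maketitle

\section{Introduction and main results}

The motion of a clamped string or membrane under a nonlinear restoring force is described by a semilinear wave equation. A \emph{free vibration} of period $T$ is a nontrivial solution of
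\begin{equation}\label{1.1}
\begin{cases}
u_{tt}-\Delta u+f(u)=0&\text{in }\R\times\Omega,\\
u=0&\text{on }\R\times\partial\Omega,\\
u(t+T,x)=u(t,x).
\end{cases}
\end{equation}
We take $\Omega=(0,L_1)\times\dots\times(0,L_n)$ and prescribe $T$. The action functional of \eqref{1.1} is strongly indefinite, and its compactness properties for $n\geq2$ are very different from those for $n=1$.

For $n=1$ and $T/L_1\in\Q$, Rabinowitz \cite{Rab} proved that a free vibration exists when $f$ is increasing and superlinear. Brezis, Coron and Nirenberg \cite{BCN} gave a proof by duality, Coron \cite{Cor} treated nonmonotone $f$, and Amann and Zehnder \cite{AZ} treated asymptotically linear $f$. See \cite{Bre} for a survey and \cite{McK} for some irrational periods. For rational $T/L_1$ the operator $\Box=\partial_t^2-\Delta$ has a compact inverse on the complement of its kernel, and this is the basis of the theory.

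For $n\geq2$, variational results are available in geometries which keep some of this compactness. These include spheres \cite{Zho} and radial functions on a ball \cite{BM,CZ}. On a box with $T/L_i\in\Q$ every eigenvalue of $\Box$ has infinite multiplicity, and these methods do not apply.

A second line of work uses Nash--Moser schemes or Lindstedt series. After Craig and Wayne \cite{CW}, higher dimensional problems were solved in this way by Bourgain \cite{Bou}, Berti and Bolle \cite{BB}, and Gentile and Procesi \cite{GP}. There the amplitude or the nonlinearity is small, and the frequency belongs to a Cantor set produced by the proof. Thus the period cannot be prescribed.

This leaves the following questions.

\smallskip
{\it (Q$_1$) Does Rabinowitz's theorem hold on a box of dimension $n\geq2$? For instance, does $u_{tt}-\Delta u+u^3=0$ have a $2\pi$-periodic free vibration on $(0,\pi)^n$?}

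{\it (Q$_2$) Is a restriction of Sobolev type on the growth of $f$ needed?}

{\it (Q$_3$) When do free vibrations exist if $f$ is asymptotically linear?}
\smallskip

We answer these questions for odd nonlinearities. We know of no earlier answer to (Q$_1$), even for the cubic equation on the square.

\begin{definition}
A function $h:\R\to\R$ has \emph{subcritical exponential growth} if $h(t)=o(e^{\beta t^2})$ as $|t|\to\infty$ for every $\beta>0$.
\end{definition}

We use the following conditions.

\smallskip
\noindent(T) $L_i^2/T^2\in\Q$ for $i=1,\dots,n$. If $n=1$, then in addition $L_1/T\notin\Q$.

\noindent(H$_1$) $f\in C^\infty(\R)$ is odd, and $f$ and all its derivatives have subcritical exponential growth.

\noindent(H$_2$) $f'(0)\geq0$, and $f(t)/t$ is strictly increasing on $(0,\infty)$, with limit $l_0\leq+\infty$.

\noindent(H$_3$) There are $\delta,C>0$ such that $t^{1+\delta}\leq f(t)\leq t^C$ for all large $t$.
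\smallskip

Solutions are counted up to translations in time. We begin with the superlinear case.

\begin{theorem}\label{t1}
Assume (T), (H$_1$), and either (H$_2$) with $l_0=+\infty$ or (H$_3$). Then for every integer $k\geq2$, problem \eqref{1.1} has infinitely many time-dependent solutions in $C^k(\R\times\overline\Omega)$. Their $L^2$ norms over a period are unbounded.
\end{theorem}

In particular this applies to the cube $(0,\pi)^n$, $n\geq2$, with any $T\in\pi\Q$ and with $f(u)=u^3,u^5,\dots$ or $f(u)=\sinh u$. No critical exponent appears, and under (H$_3$) no monotonicity is required.

For (Q$_3$), let $\Sigma$ be the set of positive eigenvalues of $-\Box$:
\[
\Sigma=\Bigl\{\Bigl(\frac{2\pi j_0}{T}\Bigr)^2-\sum_{i=1}^n\Bigl(\frac{\pi j_i}{L_i}\Bigr)^2:\ j_0,\dots,j_n\in\{1,2,\dots\}\Bigr\}\cap(0,\infty).
\]

\begin{theorem}\label{t2}
Assume (T), (H$_1$) and (H$_2$).

\noindent(1) If $\Sigma\cap(f'(0),l_0)\neq\emptyset$, then for every $k\geq2$ problem \eqref{1.1} has infinitely many time-dependent solutions of class $C^k$.

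\noindent(2) If $\Sigma\cap(f'(0),l_0)=\emptyset$, then zero is the only bounded weak solution of \eqref{1.1}.
\end{theorem}

For example, on $(0,\pi)^2$ with $T=2\pi$ and $f'(0)=0$, free vibrations exist if and only if $l_0>1$.

Both existence statements follow from one criterion. Let $Z$ be a standard Gaussian variable and set
\begin{equation}\label{1.2}
g(\sigma)=\E f'(\sigma Z)=\sigma^{-1}\E\bigl[f(\sigma Z)Z\bigr],\qquad\sigma>0.
\end{equation}

\begin{theorem}\label{t3}
Assume (T) and (H$_1$), and let $\sigma>0$ satisfy $g(\sigma)\in\Sigma$ and $g'(\sigma)\neq0$. Then for all $k\geq2$ and $\eta>0$ there is a sequence of solutions $u_m\in C^k(\R\times\overline\Omega)$ of \eqref{1.1}, odd in $t$, such that

\noindent(1) $\{u_m\}$ is bounded in $L^\infty$ and $u_m\rightharpoonup0$ in $L^2((0,T)\times\Omega)$;

\noindent(2) the mean value of $u_m^2$ differs from $\sigma^2$ by less than $\eta$.
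\end{theorem}

\begin{remark}
The reduction in Section 3.1 follows the one in the construction of multi-peak solutions for planar Hamiltonian elliptic systems by Zhang, Yang, Zhang and Zhong \cite{ZYZZ}, which builds on Ramos and Tavares \cite{RT}. In that construction one maximizes the functional over a subspace where it is concave and imposes one Nehari constraint for each peak. The constraints are solved by a change of sign, and exponential growth is controlled by the Trudinger--Moser inequality. Section 3 has analogous steps for peaks located in frequency space. There are two main differences.

(1) The number $N$ of peaks has to be large. The counterpart of the Trudinger--Moser inequality is Lemma \ref{l2.3}, which is uniform in $N$. For large $N$ the linearized operator depends on $f$, to leading order, only through $g(\sigma)$ and $g'(\sigma)$.

(2) In \cite{ZYZZ} compactness is restored by a penalization. Here infinitely many modes resonate with the peaks, and we invert the linearized operator on them directly in Section 4. Choosing the excited modes generically, so that resonant blocks are small, is an idea from the work of Procesi and Procesi \cite{PP} on the Schr\"odinger equation. Inverting such blocks by a parity argument goes back to Gentile and Procesi \cite{GP}.
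\end{remark}

\begin{remark}
The theorem of \cite{Rab} does not require $f$ to be odd, of class $C^\infty$ or of restricted growth. We need these properties, and we do not treat periods which violate (T).
\end{remark}

Section 2 contains the variational setting, and Section 3 solves the limit problem. Theorem \ref{t3} is proved in Section 4, and Theorems \ref{t1} and \ref{t2} in Section 5.

\section{Variational setting}

Put $D=n+1$. All tori carry the normalized Haar measure, $|\cdot|_r$ is the $L^r$ norm and $\langle\cdot,\cdot\rangle$ is the $L^2$ product. The coordinatewise product of two vectors is written $p\odot x$. A function on $\T^D$ is called \emph{odd} if it is odd in each variable. In Sections 2--4 the hypotheses of Theorem \ref{t3} are in force.

Use $2\pi t/T$ and $\pi x_i/L_i$ as new variables $x_0,\dots,x_n$. By (T), after multiplying the equation by a positive constant we have $\Box=-\sum_{i=0}^na_i\partial_i^2$ with \emph{integers} $a_0<0<a_1,\dots,a_n$. This multiplies $f$, $g$ and $\Sigma$ by the same constant. Then
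\[
\Box e^{{\rm i}j\cdot x}=d(j)e^{{\rm i}j\cdot x},\qquad d(j)=\sum_{i=0}^na_ij_i^2,
\]
and we write $d(\cdot,\cdot)$ for the associated bilinear form. It is enough to find odd solutions of
\begin{equation}\label{2.1}
\Box u+f(u)=0\quad\text{on }\T^D.
\end{equation}
With $F(t)=\int_0^tf$, the functional of \eqref{2.1} is
\[
\Phi(u)=\frac12\sum_jd(j)|\hat u(j)|^2+\int F(u).
\]
We set
\[
\alpha=g(\sigma)\in\Sigma,\qquad\gamma=\E f'''(\sigma Z)=g'(\sigma)/\sigma\neq0 .
\]

\subsection{The position of the peaks}
Let $X=\{z\in\mathbb C^D:d(z)=-\alpha\}$. This quadric is irreducible, and so is $X^N$. Points of $X^N$ are written $\mathbf p=(p_1,\dots,p_N)$, with $p_\nu=(p_{\nu,0},\dots,p_{\nu,n})$. Division by the polynomials $d(p_\nu)+\alpha$ shows that
\begin{equation}\label{2.2}
\begin{gathered}
\text{the monomials of degree at most one in each }p_{\nu,0}\\
\text{form a basis of the polynomial functions on }X^N.
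\end{gathered}
\end{equation}

\begin{lemma}\label{l2.1}
For every $N$ there is a sequence of integer points $\mathbf p^m\in X^N$ with the following property: a rational polynomial which does not vanish identically on $X^N$ is nonzero at $\mathbf p^m$ for all large $m$.
\end{lemma}

\begin{proof}
Since $\alpha\in\Sigma$, $X$ has an integer point. If $n\geq2$, then $SO(d,\Z)$ is a lattice in $SO(d,\R)\cong SO(n,1)$ by \cite{BHC}. It is therefore Zariski dense in $SO(d,\mathbb C)$ by Borel's density theorem \cite{Bor}. By Witt's theorem the latter group is transitive on $X$, so the integer points are Zariski dense in $X$. If $n=1$, then $-a_0a_1$ is not a square by (T). Pell's equation then gives infinitely many integer points on the curve $X$, and the same conclusion holds.

Hence the integer points are Zariski dense in $X^N$. Enumerate the polynomials in the statement, and choose $\mathbf p^m$ where the product of the first $m$ of them is nonzero.
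\end{proof}

For $l=(l^1,\dots,l^N)\in(\Z^D)^N=\Z^{DN}$, let $|l|$ be the $\ell^1$ norm and put
\[
\supp l=\{\nu:l^\nu\neq0\},\qquad q(l)=\sum_{\nu=1}^Nl^\nu\odot p_\nu .
\]
The value of $q(l)$ at $\mathbf p^m$ is denoted by $q_m(l)$. On $X^N$ we have
\begin{equation}\label{2.3}
\begin{aligned}
d(q(l))={}&-\alpha\sum_\nu(l^\nu_0)^2+\sum_\nu\sum_{i=1}^na_i\bigl[(l^\nu_i)^2-(l^\nu_0)^2\bigr]p_{\nu,i}^2\\
&+2\sum_{\nu<\mu}\sum_{i=0}^na_i\,l^\nu_il^\mu_i\,p_{\nu,i}p_{\mu,i}.
\end{aligned}
\end{equation}
Let $\mathcal D$ be the set of those $l$ such that, for some $\nu$, $\supp l\subset\{\nu\}$ and $l^\nu=s\omega$ with an integer $s\geq0$ and $\omega\in\{\pm1\}^D$. For such $l$ we have $d(q(l))=-\alpha s^2$.

\begin{lemma}\label{l2.2}
(1) On any given finite set, $q_m$ is injective for large $m$.

\noindent(2) If $l\notin\mathcal D$, then $|d(q_m(l))|\to\infty$. Moreover $|p^m_\nu|\to\infty$ for each $\nu$.
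\end{lemma}

\begin{proof}
If $l\neq0$, then $q(l)$ does not vanish identically on $X^N$, which gives (1). If $l\notin\mathcal D$, then $d(q(l))$ is nonconstant by \eqref{2.2} and \eqref{2.3}. So the integers $d(q_m(l))$ take each value finitely often. The same holds for $p^m_{\nu,0}$.
\end{proof}

\subsection{The limit functional}
Points of $\T^{DN}$ are written $\theta=(\theta^1,\dots,\theta^N)$ with $\theta^\nu\in\T^D$. For a continuous function $W$ on $\T^{DN}$ put
\[
(\iota_mW)(x)=W(p_1^m\odot x,\dots,p^m_N\odot x),\qquad x\in\T^D .
\]
Then $\iota_me^{{\rm i}l\cdot\theta}=e^{{\rm i}q_m(l)\cdot x}$ and $\iota_mf(W)=f(\iota_mW)$.

The functions $\psi_s(y)=2^{D/2}\prod_{i=0}^n\sin(sy_i)$, $s\geq1$, are orthonormal on $\T^D$, and
\[
\kappa:=\int\psi_1^4=(3/2)^D\neq3 .
\]
Let $H$ be the space of real series $v=\sum_sc_s\psi_s$ with $\|v\|^2=\sum_ss^2c_s^2<\infty$, and let
\[
E=\Bigl\{U=\sum_{\nu=1}^Nu_\nu(\theta^\nu):u_\nu\in H\Bigr\},\qquad\|U\|^2=\sum_\nu\|u_\nu\|^2 .
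\]
Define the operator $\Lambda$ by $\Lambda\psi_s(\theta^\nu)=s^2\psi_s(\theta^\nu)$. For smooth $U\in E$ we have
\begin{equation}\label{2.4}
\Box\,\iota_mU=-\alpha\,\iota_m\Lambda U .
\end{equation}
Accordingly, the limit of $\Phi\circ\iota_m$ is the functional
\[
I(U)=-\frac\alpha2\|U\|^2+\int_{\T^{DN}}F(U),\qquad U\in E .
\]

\begin{lemma}\label{l2.3}
If $U\in E$ and $\|U\|\leq1$, then $\int\exp(2^{-D-3}U^2)\leq3$.
\end{lemma}

\begin{proof}
The variables $u_\nu(\theta^\nu)$ are independent with mean zero, and $|u_\nu|_\infty^2\leq2^{D+1}\|u_\nu\|^2$ by the Cauchy--Schwarz inequality. By Hoeffding's inequality \cite{Hoe}, the set $\{|U|>t\}$ has measure at most
\[
2\exp\Bigl(-t^2\Big/2\sum_\nu|u_\nu|_\infty^2\Bigr)\leq2\exp(-2^{-D-2}t^2).
\]
Integration in $t$ gives the claim.
\end{proof}

By (H$_1$) and Lemma \ref{l2.3}, for all $j\geq0$, $r<\infty$ and $R>0$ there is $C$ independent of $N$ such that
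\begin{equation}\label{2.5}
|U|_r\leq C\|U\|,\qquad\Bigl|\sup_{|t|\leq R}|f^{(j)}(U+t)|\Bigr|_r\leq C\quad\text{if }\|U\|\leq R .
\end{equation}
Thus $I\in C^2(E)$. On balls of fixed radius, $I'$ and $I''$ are Lipschitz continuous uniformly in $N$.

\section{The limit problem}

In this section $N\to\infty$, and constants do not depend on $N$. For $v\in H$ put
\[
U_v=N^{-1/2}\sum_{\nu=1}^Nv(\theta^\nu),\qquad U_v^{(r)}=N^{-1/2}\sum_{\nu>r}v(\theta^\nu).
\]
Note that $\|U_v\|=\|v\|$ and $|U_v|_2=|v|_2$. Let $\E_r$ denote integration in $\theta^{r+1},\dots,\theta^N$, and let
\[
b_r=\int f'(U^{(r)}_v),\qquad\gamma_v=\E f'''(|v|_2Z).
\]

\begin{lemma}\label{l3.1}
Uniformly in $\theta^1,\theta^2$ and for $v$ in bounded subsets of $H$, we have $b_1=\E f'(|v|_2Z)+o(1)$ and
\begin{align}
N^{1/2}\E_1f(U_v)&=b_1v+\frac{\gamma_v}{6N}v^3+o(1/N),\label{3.1}\\
\E_1f'(U_v)&=b_1+\frac{\gamma_v}{2N}v^2+o(1/N),\label{3.2}\\
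\E_2f'(U_v)&=b_2+\frac{\gamma_v}{2N}\bigl(v(\theta^1)+v(\theta^2)\bigr)^2+o(1/N).\label{3.3}
\end{align}
\end{lemma}

\begin{proof}
The functions $v$ are uniformly bounded. The central limit theorem for triangular arrays and the uniform integrability given by \eqref{2.5} yield
\[
\int f^{(j)}(U_v^{(r)})=\E f^{(j)}(|v|_2Z)+o(1)
\]
for fixed $j$ and $r$. For even $j$ the left side is zero, since $f^{(j)}$ is odd and $U_v^{(r)}$ has a symmetric law. Now apply Taylor's formula at $U_v^{(1)}$ or $U_v^{(2)}$, and bound the remainder by \eqref{2.5}.
\end{proof}

Let $\xi=\sum_\nu\xi_\nu(\theta^\nu)\in E$. By permutation symmetry,
\begin{equation}\label{3.4}
I''(U_v)(\xi,\xi)=\sum_\nu Q_1(\xi_\nu,\xi_\nu)+\sum_{\nu\neq\mu}Q_2(\xi_\nu,\xi_\mu)
\end{equation}
with symmetric bilinear forms $Q_1,Q_2$ on $H$. Since the elements of $H$ have mean zero, \eqref{3.2} and \eqref{3.3} give
\begin{equation}\label{3.5}
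\begin{aligned}
Q_1(\zeta,\zeta)&=-\alpha\|\zeta\|^2+b_1|\zeta|_2^2+\frac{\gamma_v}{2N}\int v^2\zeta^2+o(1/N)|\zeta|_2^2,\\
Q_2(\zeta,\zeta)&=\frac{\gamma_v}{N}\langle v,\zeta\rangle^2+o(1/N)|\zeta|_2^2 .
\end{aligned}
\end{equation}

\subsection{Functional reduction}
Write $E=E^+\oplus E^-$. Here $E^+$ is spanned by the $N$ peaks $\psi_1(\theta^\nu)$, and $E^-$ is the closed span of the overtones $\psi_s(\theta^\nu)$, $s\geq2$. Let $U_*=U_{\sigma\psi_1}\in E^+$.

\begin{lemma}\label{l3.2}
There are $r_1\geq r_2>0$ such that the following holds for large $N$. If $w\in E^+$ and $\|w-U_*\|\leq r_2$, then $\xi\mapsto I(w+\xi)$ has a unique maximum point $h(w)$ in $\{\xi\in E^-:\|\xi\|\leq r_1\}$. It is an interior point and depends continuously on $w$. Moreover, uniformly for $|t-\sigma|\leq r_2$,
\[
U_{t\psi_1}+h(U_{t\psi_1})=U_{v_t}\quad\text{with}\quad\|v_t-t\psi_1\|=O(1/N).
\]
\end{lemma}

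\begin{proof}
For $\xi\in E^-$ we have $\|\xi\|^2\geq4|\xi|_2^2$ and $\langle\psi_1,\xi_\nu\rangle=0$. By \eqref{3.4} and \eqref{3.5},
\[
I''(U_*)(\xi,\xi)=-\alpha\|\xi\|^2+(\alpha+o(1))|\xi|_2^2\leq-\bigl(\tfrac34\alpha+o(1)\bigr)\|\xi\|^2 .
\]
As $I''$ is uniformly Lipschitz, there is $r_1\in(0,\sigma)$ such that $I''(U)\leq-\frac\alpha2\|\cdot\|^2$ on $E^-$ whenever $\|U-U_*\|\leq2r_1$. For $\|w-U_*\|\le r_1$, strong concavity gives a unique maximum point $h(w)$. Comparing its value with $I(w)$ we get
\[
\|h(w)\|\leq\frac4\alpha\bigl\|I'(w)|_{E^-}\bigr\| .
\]
By \eqref{3.1}, for bounded $t$ and $\xi\in E^-$,
\[
|I'(U_{t\psi_1})\xi|\leq CN^{-3/2}\sum_\nu|\xi_\nu|_2\leq CN^{-1}\|\xi\| .
\]
Hence $\|h(w)\|\leq C(\|w-U_*\|+1/N)<r_1$ if $r_2$ is small and $N$ is large, and $\|h(U_{t\psi_1})\|=O(1/N)$. Continuity follows from the implicit function theorem. By uniqueness, $h(U_{t\psi_1})$ is invariant under permutations of the $\theta^\nu$.
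\end{proof}

Let $J(w)=I(w+h(w))$ be the reduced functional. A point $w=\sum_\nu t_\nu\psi_1(\theta^\nu)$ with all $t_\nu\neq0$ gives a critical point $w+h(w)$ of $I$ exactly when it satisfies the $N$ Nehari constraints
\begin{equation}\label{3.6}
J'(w)\bigl[t_\nu\psi_1(\theta^\nu)\bigr]=0,\qquad\nu=1,\dots,N .
\end{equation}

\subsection{The multi-peak solution}

\begin{lemma}\label{l3.3}
For large $N$, $I$ has a smooth critical point $U=U_v$ with $v\to\sigma\psi_1$ in $H$ and
\begin{equation}\label{3.7}
b_1=\alpha-\frac{\gamma\sigma^2\kappa}{6N}+o(1/N).
\end{equation}
The form $I''(U)$ has trivial kernel. The function $G=f(U)-\alpha\Lambda U$ satisfies $\hat G(l)=0$ for all $l\in\mathcal D$.
\end{lemma}

\begin{proof}
{\bf Step 1. Existence.} For $w=U_{t\psi_1}$ the constraints \eqref{3.6} coincide. By \eqref{3.1} they read
\begin{equation}\label{3.8}
(b_1-\alpha)t+\frac{\gamma_{v_t}}{6N}\int v_t^3\psi_1+o(1/N)=0 .
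\end{equation}
The left side is continuous in $t$ and converges uniformly to $(g(t)-\alpha)t$, which changes sign at $\sigma$. So it has a zero $t_N\to\sigma$. Put $v=v_{t_N}$. Then \eqref{3.8} gives \eqref{3.7}.

{\bf Step 2. Regularity.} We have $\E_1f(U)=\tilde f(v)$, where
\[
\tilde f(y)=\int f\bigl(N^{-1/2}y+U_v^{(1)}\bigr)
\]
is smooth and odd. If $v=\sum c_s\psi_s$, the equation $I'(U)=0$ says that $\alpha s^2c_s=N^{1/2}\langle\tilde f(v),\psi_s\rangle$. So $v\in H^j(\T^D)\cap L^\infty$ implies $v\in H^{j+2}(\T^D)$, and $v$ is smooth. The function $\E_1G$ is odd on $\T^D$ and orthogonal to every $\psi_s$. Hence its Fourier coefficients vanish at all points $s\omega$. By symmetry, $\hat G=0$ on $\mathcal D$.

{\bf Step 3. Nondegeneracy.} Identify $E$ with $H\otimes\R^N$ and split $\R^N$ into the constant vectors and their orthogonal complement. By \eqref{3.4}, $I''(U)$ is the direct sum of $Q_1+(N-1)Q_2$ and $N-1$ copies of $Q_1-Q_2$.

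By \eqref{3.5}, the first form converges in norm to the invertible form
\[
\sum_sc_s\psi_s\longmapsto\gamma\sigma^2c_1^2-\alpha\sum_{s\geq2}(s^2-1)c_s^2 .
\]
The second form is at most $-\frac\alpha2\|\cdot\|^2$ on $\psi_1^\perp$. Its mixed part between $\psi_1$ and $\psi_1^\perp$ is $O(1/N)$, and by \eqref{3.7}
\[
(Q_1-Q_2)(\psi_1,\psi_1)=\frac{\gamma\sigma^2}{N}\Bigl(-\frac\kappa6+\frac\kappa2-1\Bigr)+o(1/N).
\]
Its Schur complement on $\psi_1$ is therefore $\gamma\sigma^2(\kappa/3-1)/N+o(1/N)$, which is nonzero.
\end{proof}

From now on $U$ is this critical point, and
\[
V=f'(U),\qquad\Psi=\sum_{\nu=1}^N\psi_1(\theta^\nu).
\]

\begin{lemma}\label{l3.4}
We have $|V|_2\leq C$ and

\noindent(1) $\hat V(0)=\alpha+\dfrac{\gamma\sigma^2}{2N}\Bigl(1-\dfrac\kappa3\Bigr)+o(1/N)$;

\noindent(2) for each fixed $r$, $|\hat V(l)|\leq C_rN^{-r/2}$ whenever $\#\supp l\geq r$;

\noindent(3) $\hat V(l)=\dfrac{\gamma\sigma^2}{2N}\widehat{\Psi^2}(l)+o(1/N)$, uniformly in $l\neq0$.
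\end{lemma}

\begin{proof}
The $L^2$ bound is \eqref{2.5}, and (1) follows from \eqref{3.2} and \eqref{3.7}.

For (2) we may assume $\{1,\dots,r\}\subset\supp l$. A function which is independent of one of $\theta^1,\dots,\theta^r$ has zero Fourier coefficient at $l$. So $V$ has the same coefficient at $l$ as the mixed difference
\[
\sum_{A\subset\{1,\dots,r\}}(-1)^{r-\#A}f'\Bigl(U_v^{(r)}+N^{-1/2}\sum_{\nu\in A}v(\theta^\nu)\Bigr).
\]
By \eqref{2.5} this difference has $L^1$ norm $O(N^{-r/2})$.

Finally, (3) follows from \eqref{3.3} if $\#\supp l\leq2$. Otherwise $\widehat{\Psi^2}(l)=0$, and (3) follows from (2) with $r=3$.
\end{proof}

Let $\mathcal E=\{l\neq0:\widehat{\Psi^2}(l)\neq0\}$. We have $\psi_1^2=\prod_i(1-\cos2y_i)$ and $\hat\psi_1(\omega)=\pm{\rm i}^{D}2^{-D/2}$. Hence every $l\in\mathcal E$ is of one of two kinds:
\begin{equation}\label{3.9}
2^D\widehat{\Psi^2}(l)=
\begin{cases}
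\pm2^{D-e},&\supp l=\{\nu\},\ l^\nu\in\{0,\pm2\}^D\text{ has $e$ nonzero entries},\\
\pm2,&\supp l=\{\nu,\mu\},\ \nu\ne\mu,\ l^\nu,l^\mu\in\{\pm1\}^D .
\end{cases}
\end{equation}
These integers are even, except when $e=D$.

\section{Proof of Theorem \ref{t3}}

We shall solve \eqref{2.1} near $\iota_mU$. The main step is a bound for the inverse of $\Box+\iota_mV$ which is uniform in $m$.

\subsection{Resonant clusters}
Let $\F$ be a field containing $\Q$. We call $\mathbf p\in\F^{DN}$ \emph{generic} if the rational polynomials vanishing at $\mathbf p$ are exactly those vanishing on $X^N$.

\begin{lemma}\label{l4.1}
Let $\mathbf p$ be generic, $P\in\F^D$ and $\delta\in\Z$. Put
\[
S=\{l\in\Z^{DN}:d(P+q(l))=\delta\}.
\]

\noindent(1) For $A\subset\{1,\dots,N\}$, at most $2(\#A+1)^D$ elements of $S$ are supported in $A$.

\noindent(2) Suppose $P\notin q(\Z^{DN})$, and let $l_{(0)},l_{(1)},\dots$ be elements of $S$. Then there are at most $D$ indices $c\geq1$ such that
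\[
\supp(l_{(c)}-l_{(0)})\not\subset\bigcup_{c'<c}\supp(l_{(c')}-l_{(0)}).
\]
\end{lemma}

\begin{proof}
(1) Let $S'\subset S$ be a finite set of elements supported in $A$. Let $\mathcal W\subset\Q^{S'}$ be the space of restrictions to $S'$ of rational affine functions of $l$. On $S'$ we have
\[
d(q(l))=\delta-d(P)-2d(P,q(l)),
\]
which is an $\F$-linear combination of elements of $\mathcal W$. So every rational linear form on $\Q^{S'}$ which annihilates $\mathcal W$ also annihilates $l\mapsto d(q(l))$. The monomials in $\mathbf p$ that occur in \eqref{2.3} are linearly independent over $\Q$, by \eqref{2.2}. It follows that the functions
\[
l^\nu_il^\mu_i\ \ (\nu\neq\mu),\qquad(l^\nu_i)^2-(l^\nu_0)^2,\qquad\sum_{\nu\in A}(l^\nu_0)^2
\]
belong to $\mathcal W$.

Write $\equiv$ for equality on $S'$ up to polynomials of lower degree. For $\mu\neq\nu$ we obtain $l_i^\nu(l^\mu_0)^2\equiv l^\nu_i(l^\mu_i)^2\equiv0$. Consequently
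\[
l^\nu_i(l^\nu_0)^2\equiv-\sum_{\mu\neq\nu}l^\nu_i(l^\mu_0)^2\equiv0 .
\]
So every monomial of degree at least three which contains a square is $\equiv0$. By induction on the degree, every polynomial agrees on $S'$ with a linear combination of the following monomials: the $(l_0^\nu)^2$, and those containing at most one factor $l_i^\nu$, $\nu\in A$, for each $i$. Every function on a finite set is a polynomial. Therefore
\[
\#S'\leq\#A+(\#A+1)^D .
\]

(2) Replacing $P$ by $P+q(l_{(0)})$, we may assume $l_{(0)}=0$. Then
\begin{equation}\label{4.1}
d(q(l))+2d(P,q(l))=0\quad\text{for }l\in S .
\end{equation}
Let $\nu$ belong to $\supp l_{(c)}$ and to none of the earlier supports. It suffices to show that $q(l_{(c)})$ is not in the $\F$-span of the $q(l_{(c')})$, $c'<c$. Indeed, this can happen at most $D$ times.

Let $\K$ be the field generated by the coordinates of the $p_\mu$, $\mu\neq\nu$, and put $z=p_\nu$. By \eqref{2.2}, the elements $1,z_0,\dots,z_n,z_1^2,\dots,z_n^2$ are linearly independent over $\K$. Let $W\subset\K^D$ be the $\K$-span of the $q(l_{(c')})$, $c'<c$. By \eqref{4.1}, $d(P,\cdot)$ maps $W$ into $\K$. Write
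\[
q(l_{(c)})=q'+\lambda\odot z,\qquad q'\in\K^D\cap q(\Z^{DN}),\quad\lambda=l^\nu_{(c)}\neq0 .
\]

Suppose that this vector lies in the $\F$-span of $W$. Applying the $\K$-linear forms which annihilate $W$, we find that $q'\in W$ and $\lambda_ie_i\in W$ for all $i$, where $e_0,\dots,e_n$ is the standard basis. Equation \eqref{4.1} for $l_{(c)}$ becomes
\[
\sum_ia_i\lambda_i^2z_i^2+2\sum_id(P+q',\lambda_ie_i)\,z_i+\bigl[d(q')+2d(P,q')\bigr]=0,
\]
and all its coefficients lie in $\K$. Eliminate $z_0^2$ by means of $d(z)=-\alpha$. The quadratic terms show that all $\lambda_i^2$ are equal, hence nonzero. The linear terms then give $P=-q'\in q(\Z^{DN})$, a contradiction.
\end{proof}

Given $B>\alpha$ and $\rho\geq2D$, define the following sets, which may depend on $m$:
\[
\mathcal R=\{j\in\Z^D:|d(j)|\leq B\},\qquad\mathcal R_0=\mathcal R\cap q_m(\mathcal D),\qquad\mathcal R_1=\mathcal R\setminus\mathcal R_0,
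\]
\[
\mathcal X=\{j\in\mathcal R_1:d(j)=-\alpha\},\qquad S(j,\delta)=\{l:|l|\leq\rho,\ d(j+q_m(l))=\delta\}.
\]
We make $\mathcal X$ a graph by joining $j$ and $j'$ when $j'-j\in q_m(\mathcal E)$.

\begin{lemma}\label{l4.2}
Fix $N$, $B$ and $\rho$. For all large $m$ the following holds.

\noindent(1) If $j\in\mathcal R_0$ and $|l|\leq\rho$, then $j+q_m(l)\notin\mathcal R_1$.

\noindent(2) If $j\in\mathcal R_1$ and $|\delta|\leq B$, then $\#S(j,\delta)\leq2(N+1)^D$. For each $r$, at most $2((D+1)r+1)^D$ elements $l\in S(j,\delta)$ have $\#\supp l\leq r$.

\noindent(3) Each connected component of $\mathcal X$ has at most $C_0:=2(2D+1)^D$ points.

\noindent(4) No edge of $\mathcal X$ has the form $j'-j=2\omega\odot p^m_\nu$ with $\omega\in\{\pm1\}^D$.
\end{lemma}

\begin{proof}
(1) There are finitely many $l'\in\mathcal D$ with $|d(q(l'))|\leq B$. Apply Lemma \ref{l2.2}(2) to the finitely many sums $l'+l$.

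(2) Suppose that the claim fails at points $j_m\in\mathcal R_1$ along a subsequence. We may assume that $\delta$ and the finite set $S(j_m,\delta)$ do not depend on $m$. Let $\F$ be the ultrapower of $\Q$ with respect to a free ultrafilter on this subsequence. By Lemma \ref{l2.1}, the class $\mathbf p$ of $(\mathbf p^m)$ is generic.

The class $P$ of $(j_m)$ is not in $q(\Z^{DN})$. Otherwise $j_m=q_m(l)$ for a fixed $l$ and infinitely many $m$. Then $l\in\mathcal D$ by Lemma \ref{l2.2}(2), and $j_m\in\mathcal R_0$, which is false.

The set $S(j_m,\delta)$ is contained in the set $S$ of Lemma \ref{l4.1}, so part (1) of that lemma gives the first bound. List its elements with $\#\supp l\leq r$. By part (2), their supports cover at most $(D+1)r$ indices, and part (1) gives the second bound. This contradicts the choice of $j_m$.

(3) Suppose that $\mathcal X$ contains a connected set of $C_0+1$ points along a subsequence. Using a spanning tree, write these points as $j_m+q_m(l_{(c)})$, $0\leq c\leq C_0$. Here $l_{(0)}=0$, the $l_{(c)}$ are distinct, and each $l_{(c)}$ with $c\geq1$ differs from an earlier one by an element of $\mathcal E$. We may assume that the $l_{(c)}$ do not depend on $m$.

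Define $P$ as in (2) and take $\delta=-\alpha$. Each $l_{(c)}$ adds at most two indices to the union of the earlier supports. By Lemma \ref{l4.1}(2), all $l_{(c)}$ are therefore supported in a set of at most $2D$ indices. This contradicts Lemma \ref{l4.1}(1).

(4) Let $p=\omega\odot p_\nu^m$, and suppose $j=y-p$ and $j'=y+p$. From $d(j)=d(j')=d(p)=-\alpha$ we get $d(y,p)=0$ and $d(y)=0$. The form $d$ has signature $(n,1)$ and $d(p)<0$, so $d$ is positive definite on the $d$-orthogonal complement of $p$. Hence $y=0$ and $j'=p\in\mathcal R_0$, a contradiction.
\end{proof}

\subsection{The linearized operator}
Let $V^\rho$ be the part of the Fourier series of $V$ with $|l|\leq\rho$. We identify $L^2(\T^D)$ with $\ell^2(\Z^D)$.

\begin{lemma}\label{l4.3}
There are $N_0$ and $C$ with the following property. Let $N\geq N_0$, $B>\alpha$ and $\rho\geq2D$. Then for $m\geq m_0(N,B,\rho)$ the compression $A_1$ of $\Box+\iota_mV^\rho$ to $\ell^2(\mathcal R_1)$ is invertible, and $\|A_1^{-1}\|\leq CN$.
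\end{lemma}

\begin{proof}
Take $m$ so large that Lemma \ref{l4.2} applies and $q_m$ is injective on $\{|l|\leq\rho\}$. All estimates below are uniform in $B$, $\rho$ and such $m$. The matrix of $A_1$ has the entries $d(j)+\hat V(0)$ on the diagonal. Off the diagonal it has the entries $\hat V(l)$, $0<|l|\leq\rho$, in the positions $(j+q_m(l),j)$.

{\bf Step 1. Row sums.} For $j\in\mathcal R_1$ and $|\delta|\leq B$ we claim that
\begin{equation}\label{4.2}
\sum_{0\neq l\in S(j,\delta)}\Bigl|\hat V(l)-\frac{\gamma\sigma^2}{2N}\widehat{\Psi^2}(l)\Bigr|=o(1/N),\qquad\sum_{0\neq l\in S(j,\delta)}|\hat V(l)|\leq\frac CN .
\end{equation}
By Lemma \ref{l4.2}(2), the number of terms with $\#\supp l<2D+4$ is bounded independently of $N$. To these we apply Lemma \ref{l3.4}(3) and \eqref{3.9}. There are at most $2(N+1)^D$ other terms, and each is $O(N^{-D-2})$ by Lemma \ref{l3.4}(2). This proves \eqref{4.2}.

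{\bf Step 2. The resonant level.} By Lemma \ref{l3.4}(1), \eqref{4.2} and Schur's test, the compression of $A_1$ to $\ell^2(\mathcal X)$ equals
\[
\frac{\gamma\sigma^2}{2^{D+1}N}\,\mathbf M+o(1/N)
\]
in operator norm. The matrix $\mathbf M$ has the diagonal entries
\[
2^D(1-\kappa/3)=2^D-3^{D-1},
\]
the entries \eqref{3.9} on the edges of $\mathcal X$, and zeros elsewhere.

By Lemma \ref{l4.2}(3), $\mathbf M$ is a direct sum of integer matrices of size at most $C_0$, whose entries are bounded by $3^D$. The diagonal entries are odd. By Lemma \ref{l4.2}(4), all other entries are even. So every block has odd determinant, and Cramer's rule bounds $\|\mathbf M^{-1}\|$ in terms of $D$ alone. For large $N$ the compression of $A_1$ to $\ell^2(\mathcal X)$ thus has an inverse of norm at most $CN$.

{\bf Step 3. The other levels.} Put $\lambda(j)=\max\{1,|d(j)+\alpha|\}$. For $j\in\mathcal R_1$ we have
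\begin{equation}\label{4.3}
\sum_{|\delta|\leq B}\ \sum_{0\neq l\in S(j,\delta)}\frac{|\hat V(l)|}{\max\{1,|\delta+\alpha|\}}\leq\frac{C\log N}{N}.
\end{equation}
For $|\delta+\alpha|\leq N^{D+2}$ this follows from \eqref{4.2}, because $\delta$ runs over integers. By the Cauchy--Schwarz inequality, the remaining levels contribute at most
\[
|V|_2\Bigl(2(N+1)^D\sum_{|\delta+\alpha|>N^{D+2}}|\delta+\alpha|^{-2}\Bigr)^{1/2}\leq\frac CN .
\]

Consider $\tilde A=\lambda^{-1/2}A_1\lambda^{-1/2}$. By \eqref{4.3} and Schur's test with the weight $\lambda^{-1/2}$, its off-diagonal part has norm $O(N^{-1}\log N)$. On $\mathcal R_1\setminus\mathcal X$ its diagonal entries have modulus at least $1/2$, since $\hat V(0)\to\alpha$. So the block of $\tilde A$ on this set has an inverse of norm at most $4$.

The Schur complement of that block differs from the operator of Step 2 by $O(N^{-2}\log^2N)=o(1/N)$. Hence $\|\tilde A^{-1}\|\leq CN$. Since $\lambda\geq1$, the same bound holds for $A_1^{-1}$.
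\end{proof}

We now fix $N\geq N_0$ so large that $\bigl||U|_2^2-\sigma^2\bigr|<\eta$. From here on constants may depend on $N$, but not on $m$. The functions $\iota_mV$ and $\iota_mV^\rho$ are even in each variable, so multiplication by them preserves odd functions.

\begin{lemma}\label{l4.4}
There is $c>0$ such that, for all large $m$ and all odd $\xi\in L^2(\T^D)$ with $\Box\xi\in L^2$,
\[
|(\Box+\iota_mV)\xi|_2\geq c|\xi|_2 .
\]
\end{lemma}

\begin{proof}
Let $E_B\subset E$ be spanned by the $\psi_s(\theta^\nu)$ with $\alpha s^2\leq B$, and let $\Pi_B$ be the $L^2$ projection onto $E_B$. We claim that there is $c_0>0$ such that
\begin{equation}\label{4.4}
|\Pi_B(-\alpha\Lambda+V^\rho)\zeta|_2\geq c_0|\zeta|_2\qquad\text{for }\zeta\in E_B
\end{equation}
whenever $B$ and $\rho$ are large. Otherwise there are $B,\rho\to\infty$ and functions $\zeta\in E_B$ with $|\zeta|_2=1$ for which the left side tends to zero. Testing with $\zeta$ shows that these functions are bounded in $E$. The embedding $E\subset L^2$ is compact and $V^\rho\to V$ uniformly. A subsequence therefore converges to a nonzero element of the kernel of $I''(U)$, contrary to Lemma \ref{l3.3}.

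For large $m$, Lemma \ref{l2.2}(1) shows that $\iota_m$ maps $E_B$ isometrically onto the odd functions with spectrum in $\mathcal R_0$. Together with \eqref{2.4}, it also shows that $\iota_m$ carries the operator in \eqref{4.4} to the compression of $\Box+\iota_mV^\rho$ to that space. By Lemma \ref{l4.2}(1), the operator $\Box+\iota_mV^\rho$ does not couple $\mathcal R_0$ with $\mathcal R_1$. So \eqref{4.4} and Lemma \ref{l4.3} bound its compression to $\mathcal R$ from below on odd functions, by a constant $c_1>0$ independent of $B$ and $\rho$.

Write $A=\Box+\iota_mV$ and $\xi=\xi_1+\xi_2$, where $\xi_1$ is the part of $\xi$ with spectrum in $\mathcal R$. For large $m$,
\begin{align*}
c_1|\xi_1|_2&\leq|A\xi|_2+|V|_\infty|\xi_2|_2+|V-V^\rho|_\infty|\xi_1|_2,\\
B|\xi_2|_2&\leq|A\xi|_2+|V|_\infty|\xi|_2 .
\end{align*}
The claim follows once $B$ and $\rho$ are fixed large enough.
\end{proof}

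\begin{proof}[\bf Proof of Theorem \ref{t3}]
Fix an integer $\tau>k+DN/2$, so that $H^\tau(\T^{DN})\subset C^k$. For a small $\varepsilon>0$ we give $H^\tau$ the norm defined by $\|W\|_\tau^2=\sum_l(1+\varepsilon|l|)^{2\tau}|\hat W(l)|^2$.

Let $\mathcal B_m$ be the space of real odd functions in $\iota_m(H^\tau)$, with the quotient norm $\|u\|_m=\inf\{\|W\|_\tau:\iota_mW=u\}$. With $\Gamma_m=q_m(\Z^{DN})$, the Cauchy--Schwarz inequality gives
\[
\|u\|_m^2=\sum_{j\in\Gamma_m}\varpi(j)^2|\hat u(j)|^2,\qquad\varpi(j)^{-2}=\sum_{q_m(l)=j}(1+\varepsilon|l|)^{-2\tau}.
\]
The lift of minimal norm is real and depends linearly on $u$. Both $\Gamma_m$ and $\varpi$ are invariant under changes of sign of the coordinates.

{\bf Step 1. The linear part.} The operator $A=\Box+\iota_mV$ is self-adjoint on the odd functions with spectrum in $\Gamma_m$. By Lemma \ref{l4.4} its inverse has norm at most $1/c$. The ratio $\varpi(j+q_m(l))/\varpi(j)$ lies between $(1+\varepsilon|l|)^{-\tau}$ and $(1+\varepsilon|l|)^{\tau}$. Hence
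\[
\|\varpi A\varpi^{-1}-A\|_{L^2\to L^2}\leq\sum_l|\hat V(l)|\bigl((1+\varepsilon|l|)^\tau-1\bigr).
\]
Since $V$ is smooth, we can fix $\varepsilon$ independent of $m$ so that the right side is at most $c/2$. Then $A^{-1}$ has norm at most $2/c$ on $\mathcal B_m$.

The operator $K=(\Box+\frac12)^{-1}$ has norm at most $2$ on $\mathcal B_m$, and \eqref{2.1} is equivalent to
\[
\mathcal F(u):=u+K\bigl(f(u)-u/2\bigr)=0 .
\]
As $f$ is odd and $f(\iota_mW)=\iota_mf(W)$, $\mathcal F$ maps $\mathcal B_m$ to itself. At $u_m^0=\iota_mU\in\mathcal B_m$ we have $\mathcal F'(u_m^0)=KA$. Its inverse is
\[
\mathcal F'(u^0_m)^{-1}=1+A^{-1}\bigl(\tfrac12-\iota_mV\bigr),
\]
which is bounded uniformly in $m$ because $H^\tau$ is an algebra.

{\bf Step 2. The error.} By \eqref{2.4}, $\mathcal F(u_m^0)=K\iota_mG$. So Lemma \ref{l3.3} gives
\[
\|\mathcal F(u^0_m)\|_m^2\leq\sum_{l\notin\mathcal D}\frac{(1+\varepsilon|l|)^{2\tau}|\hat G(l)|^2}{(d(q_m(l))+\frac12)^2}.
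\]
This tends to zero by Lemma \ref{l2.2}(2) and dominated convergence.

{\bf Step 3. The fixed point.} Let $\mathcal N(w)=f(u^0_m+w)-f(u_m^0)-f'(u^0_m)w$. The map $W\mapsto f(W)$ is smooth on real $H^\tau$, with derivatives bounded on bounded sets. Applying this to minimal lifts, we get
\[
\|\mathcal N(w)-\mathcal N(w')\|_m\leq C(\|w\|_m+\|w'\|_m)\|w-w'\|_m
\]
on the unit ball of $\mathcal B_m$. For large $m$ the map
\[
w\longmapsto-\mathcal F'(u_m^0)^{-1}\bigl(\mathcal F(u^0_m)+K\mathcal N(w)\bigr)
\]
is therefore a contraction of a ball whose radius tends to zero. Its fixed point $w_m$ gives an odd solution $u_m=u_m^0+w_m\in C^k(\T^D)$ of \eqref{2.1}, and $|w_m|_\infty\to0$.

Finally, $|u_m^0|_\infty\leq|U|_\infty$. By Lemma \ref{l2.2}, $|u_m^0|_2\to|U|_2$ and the spectrum of $u_m^0$ eventually avoids any bounded set. This gives (1) and (2).
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}

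Take $\eta<\sigma^2$ in Theorem \ref{t3}. Then $\{u_m\}$ has no convergent subsequence in $L^2$, whereas the time translates of one function form a compact set. So the sequence contains infinitely many solutions which are distinct up to translations. They are nonzero and odd in $t$, hence time-dependent. It remains to find admissible values of $\sigma$. Note that $\Sigma\neq\emptyset$, and that $b^2\Sigma\subset\Sigma$ for all positive integers $b$.

\begin{lemma}\label{l5.1}
Under (H$_1$) and (H$_2$), $g'>0$ and $g$ maps $(0,\infty)$ onto $(f'(0),l_0)$.
\end{lemma}

\begin{proof}
Let $\chi(t)=f(t)/t$. By \eqref{1.2}, $g(\sigma)=\E[Z^2\chi(\sigma|Z|)]$. Hence $g'(\sigma)=\E[|Z|^3\chi'(\sigma|Z|)]>0$. The limits at $0$ and $\infty$ follow by dominated and monotone convergence.
\end{proof}

\begin{lemma}\label{l5.2}
Under (H$_1$) and (H$_3$), there are arbitrarily large $\sigma$ with $g(\sigma)\in\Sigma$ and $g'(\sigma)\neq0$.
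\end{lemma}

\begin{proof}
By \eqref{1.2},
\[
g(\sigma)=\frac1{\sqrt{2\pi}\,\sigma^3}\int_\R tf(t)e^{-t^2/2\sigma^2}\,dt .
\]
So $g$ is holomorphic for $|\arg\sigma|<\pi/4$. By (H$_3$) it is bounded by a power of $|\sigma|$ for large $|\sigma|$ with $|\arg\sigma|\leq\pi/5$, and $g(\sigma)\geq c\sigma^\delta$ for large real $\sigma$.

Put $R_i=(11/10)^i$. Since $\sqrt{g(R_i)}$ grows at least exponentially in $i$, there are infinitely many $i$ with
\[
\sqrt{g(R_{i+1})}-\sqrt{g(R_i)}\geq i^2 .
\]
For such $i$, some $\sigma_i\in[R_i,R_{i+1}]$ has $g'(\sigma_i)\geq1/R_i$. By Cauchy's estimate, $|g'|\leq R_i^C$ on the disc of center $\sigma_i$ and radius $\sigma_i/4$. Jensen's formula on this disc shows that $g'$ has $O(i)$ zeros in $[R_i,R_{i+1}]$.

On the other hand, fix $\alpha_0\in\Sigma$. On the same interval $g$ takes at least $i^2/\sqrt{\alpha_0}-1$ of the values $b^2\alpha_0\in\Sigma$. For large $i$, one of them is taken at a point where $g'\neq0$.
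\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t1}]
By Lemma \ref{l5.1} or Lemma \ref{l5.2}, Theorem \ref{t3} applies with arbitrarily large $\sigma$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t2}]
Part (1) follows from Lemma \ref{l5.1} and Theorem \ref{t3}.

In part (2) we have $l_0<\infty$, because $\Sigma$ is unbounded. Write $(f'(0),l_0)=(c-r,c+r)$. This interval contains no eigenvalue of $-\Box$. If $u\neq0$ is a bounded weak solution, then $|f(u)-cu|<r|u|$ wherever $u\neq0$. Expanding $u$ in eigenfunctions, we obtain
\[
r|u|_2\leq|(\Box+c)u|_2=|f(u)-cu|_2<r|u|_2,
\]
which is impossible.
\end{proof}

\end{document}
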